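\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{constr}[lem]{Construction}
\newtheorem{rmk}[lem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\En}{\mathcal E}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\st}{\operatorname{st}}

\begin{document}

\title[Diffeomorphisms of the circle and coarse embeddings]{The Novikov conjecture, diffeomorphisms of the circle and obstructions to coarse embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated group of $C^\infty$ diffeomorphisms of the circle that does not coarsely embed into Hilbert space. In each dimension at least two, we also construct a finitely generated group of diffeomorphisms that does not coarsely embed into any Schatten class. This answers two questions of Yu, each of which proposed a route to the Novikov conjecture for diffeomorphism groups. The example on the circle rests on a partial converse to Thurston's stability theorem.
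\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

According to the Novikov conjecture, the higher signatures of a closed oriented manifold depend only on its oriented homotopy type. Higher index theory deduces this from the rational strong Novikov conjecture for the fundamental group. A counterexample to the latter has recently been announced \cite{OAI}, so it matters which natural groups are covered by the known criteria. The most widely used criterion is coarse embeddability into Hilbert space \cite{Yu00,STY}, or into a Banach space with Property~(H), such as a Schatten class $C_p$ with $1\le p<\infty$ \cite{KY}. It covers all countable linear groups \cite{GHW}.

Groups of diffeomorphisms form the next natural class. Extending \cite{GWY}, Gong, Wu, Xie and Yu \cite{GWXY} proved the rational strong Novikov conjecture for the $\mu$-discrete subgroups of $\Diff(N)$, where $N$ is a closed manifold, and expressed the hope of reaching all countable subgroups. Deng and Tian \cite{DT} then showed that $\mu$-discrete groups, and their analogues defined by higher derivatives, coarsely embed into $L^p$-spaces. Yu had asked whether such embeddings always exist \cite[Section~3]{YuSurvey}:
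\begin{enumerate}
\item[(Q1)] Do all countable groups of diffeomorphisms of the circle coarsely embed into Hilbert space?
\item[(Q2)] Does each countable group of diffeomorphisms of a compact manifold coarsely embed into some $C_p$?
\end{enumerate}
We answer both questions in the negative. Below, $\Diff_c$ denotes compactly supported $C^\infty$ diffeomorphisms.

\begin{thmintro}\label{A}
There is a finitely generated subgroup of $\Diff_c((0,1))$ that does not coarsely embed into Hilbert space. In particular, the group of $C^\infty$ diffeomorphisms of the circle has a finitely generated subgroup that is not exact and does not have the Haagerup property.
\end{thmintro}

This group acts faithfully on every manifold of positive dimension, by radial diffeomorphisms of a spherical shell. From dimension two on, we obtain more.

\begin{thmintro}\label{B}
For every $d\ge2$, there is a finitely generated group of compactly supported volume-preserving $C^\infty$ diffeomorphisms of the open $d$-ball that does not coarsely embed into any Banach space whose unit sphere embeds uniformly into Hilbert space.
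\end{thmintro}

A uniform embedding is an injection that is uniformly continuous together with its inverse. By the Mazur maps \cite{Ricard}, Theorem~\ref{B} applies to all commutative and noncommutative $L^p$-spaces with $1\le p<\infty$, and in particular to all $C_p$; see \cite{CWZ} for the relation with Property~(H). By \cite{DT}, the group in Theorem~\ref{B} is not isomorphic to a $\mu$-discrete group of diffeomorphisms of any closed manifold. We stress that these groups are not presented as counterexamples to the Novikov conjecture. They show that it cannot be proved for all diffeomorphism groups by means of these embeddings.

The circle is the delicate case, because smoothness is a strong constraint in dimension one. For example, $\Diff_c((0,1))$ contains no group of intermediate growth \cite{Navas}, and does not contain the right-angled Artin group of the path with four vertices \cite{BKK}. Our main tool shows that constraints of this kind disappear after an amenable extension.

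\begin{thmintro}\label{C}
Let $\Lambda$ be a finitely generated group that is residually poly-$\Z$ or, more generally, a limit of poly-$\Z$ groups in the space of marked groups. Then $\Lambda$ is the quotient of a finitely generated subgroup of $\Diff_c((0,1))$ by a locally solvable normal subgroup.
\end{thmintro}

This is a partial converse to Thurston's theorem that $\Diff_c((0,1))$ is locally indicable \cite{Thurston}. The proofs have four ingredients.
\begin{enumerate}
\item A poly-$\Z$ group acts on a tower of $\Z$-bundles. We cut off the cocycles of the tower on shrinking balls, leaving a margin between consecutive levels. The new action can be smoothed. A short relator is damaged at one level only, so short relators commute.
\item We construct a residually poly-$\Z$ group containing amenable covers of graphs of large girth. The models for this step are the homology covers of \cite{AGS}, the groups with walls of \cite{AO}, and Osajda's residually finite non-exact groups \cite{Osajda}. We keep track of walls by right-angled Artin groups, as in \cite{HW}, in place of small cancellation theory.
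\item A central extension of Heisenberg type turns large girth into relative expansion, in the sense of Arzhantseva and Tessera \cite{AT1}. Heisenberg groups serve a related purpose in \cite{Lafforgue}. A wreath product carries the obstruction across an abelian extension. That idea comes from \cite{CI,AT2}.
\item For Schatten classes we need a Poincar\'e inequality for many powers of one fixed element. We obtain it from finite quotients, using the expanding orbits of Alon, Lubotzky and Wigderson \cite{ALW}. The passage to Banach spaces through their spheres follows \cite{Ozawa,BFGM}.
\end{enumerate}

Section~\ref{s:pre} contains preliminaries, and Section~\ref{s:act} constructs the smooth actions. Section~\ref{s:walls} builds the group with graphs of large girth. Sections~\ref{s:lamps} and~\ref{s:fixed} prove the Poincar\'e inequalities; the second of them is needed only for Theorem~\ref{B}. The main theorems are proved in Section~\ref{s:main}.

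\section{Preliminaries}\label{s:pre}

\subsection{Marked groups}
Fix a finitely generated free group $F$. Marked groups $F/N_m$ \emph{converge} to $F/N$ if, for each word $u$ and all large $m$, we have $u\in N_m\Leftrightarrow u\in N$. Every sequence has a convergent subsequence. The \emph{diagonal product} of the groups $F/N_m$ is $F/\bigcap_mN_m$.

\begin{lem}\label{glue}
Let $G$ be finitely generated and let $D\subset\R^d$ be an open ball. For each $m$, let $\mathcal R_m$ be a set of homomorphisms $G\to\Diff_c(D)$ whose $C^\infty$ closure contains the trivial one. Then there are $\rho_m\in\mathcal R_m$ and a homomorphism $G\to\Diff_c(D)$ with kernel $\bigcap_m\ker\rho_m$. It preserves volume if all $\rho_m$ do.
\end{lem}
\begin{proof}
Take disjoint balls $D_m$ converging to a point of $D$. Choose $\rho_m$ so that, after rescaling to $D_m$, the generators are $2^{-m}$-close to the identity in the $C^m$ norm. Let $G$ act by $\rho_m$ on $D_m$ and trivially elsewhere.
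\end{proof}

\begin{defn}
A subgroup $K\le G$ is \emph{accessible} if there is a chain $G=K_0\ge\dots\ge K_m=K$ with $K_{i+1}=\psi_i^{-1}(n_i\Z)$, for some homomorphisms $\psi_i\colon K_i\to\Z$ and integers $n_i\ge1$.
\end{defn}
Chains of this kind underlie Agol's RFRS condition \cite{Agol}.

\subsection{An obstruction that passes to diagonal products}
A map $f$ from a finitely generated group to a Banach space is a \emph{coarse embedding} if it is Lipschitz and $\|f(g)-f(h)\|\to\infty$ as $d(g,h)\to\infty$. We call a map from a graph to the unit sphere of a real Hilbert space \emph{$\varepsilon$-slow} if it varies by at most $\varepsilon$ along each edge.

\begin{defn}
A marked group is \emph{crowded} if for each $\delta>0$ there is $\varepsilon>0$ with the following property. For every $\varepsilon$-slow map $\xi$ on its Cayley graph and every $N$, there are an element $g$ and distinct elements $h_1,\dots,h_N$ with
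\begin{equation}\label{crowd}
\frac1N\sum_{i=1}^N\|\xi(g)-\xi(h_i)\|^2<\delta .
\end{equation}
\end{defn}

\begin{prop}\label{diag}
If amenable marked groups $G_m$ converge to a crowded group $\Delta$, then the diagonal product of some subsequence does not coarsely embed into Hilbert space.
\end{prop}
\begin{proof}
Take $\varepsilon$ for $\delta=1/4$. By compactness of the set of normalized positive definite kernels, for each $N$ there is a radius $L(N)$ such that every $\varepsilon$-slow map on the $L(N)$-ball of $\Delta$ has points satisfying \eqref{crowd}.

Suppose $m_1,\dots,m_n$ have been chosen, and let $A_n$ be the diagonal product of these $n$ groups. It is amenable. Choose a finite set $\Phi_n\subset A_n$, of size $f_n$, with $|\Phi_ns\triangle\Phi_n|\le\varepsilon^2f_n/2$ for all generators $s$. Put $N_n=2n5^{f_n}$. We require all later groups in the subsequence to have the same labelled $L(N_n)$-ball as $\Delta$. Their diagonal product $A'_n$ then has this ball too. The full diagonal product $G$ is a subgroup of $A_n\times A'_n$.

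Suppose $f$ is a coarse embedding of $G$ into Hilbert space. For small $t>0$, the positive definite kernel $\exp(-t\|f(g)-f(h)\|^2)$ gives an $(\varepsilon^2/4)$-slow map $\xi$ on $G$. There is a number $b$ such that each $\xi(g)$ has inner product greater than $1/8$ with $\xi(h)$ for at most $b$ elements $h$. Extend $\xi$ to $A_n\times A'_n$ by using mutually orthogonal copies of it on the left cosets of $G$.

For $g\in A'_n$, let $\varrho(g)$ be the average of the rank one projections onto the vectors $\xi(w,g)$, $w\in\Phi_n$. Then $\|\varrho(g)-\varrho(gs)\|_1\le\varepsilon^2$. By the Powers--St{\o}rmer inequality $\|\varrho^{1/2}-\varrho'^{1/2}\|_2^2\le\|\varrho-\varrho'\|_1$, the map $\zeta=\varrho^{1/2}$ into the Hilbert--Schmidt operators is $\varepsilon$-slow. So there are $g$ and at least $n5^{f_n}$ elements $h$ with $\|\zeta(g)-\zeta(h)\|_2^2\le1/2$.

Let $p$ be the range projection of $\zeta(g)$; its rank is at most $f_n$. For each such $h$ we have $\|(1-p)\zeta(h)\|_2^2\le1/2$, so $\|p\xi(w,h)\|^2\ge1/2$ for some $w$. The unit sphere of the range of $p$ has a $\frac12$-net with at most $5^{f_n}$ points. Hence one point of the net has inner product at least $1/2$ with $n$ of the vectors $\xi(w,h)$. Estimating the squared norm of their sum gives $n^2/4\le nb+n^2/8$. This is false for $n>8b$.
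\end{proof}

\section{Smooth actions close to the identity}\label{s:act}

\subsection{Towers and the interval}
Let $F$ be free on a finite set $S$. A \emph{tower action} is a right action of $F$ on $\Z^k$ defined inductively by
\[
(x,n)\cdot s=(x\cdot s,\ n+c_j(x,s)),\qquad x\in\Z^j,\quad 0\le j<k,\quad s\in S,
\]
for some functions $c_j\colon\Z^j\times S\to\Z$. If all $c_j$ have finite support, we call the image of $F$ in $\operatorname{Sym}(\Z^k)$ a \emph{tower group}. It is solvable. The following lemma is the classical realization of iterated wreath products by nested wandering intervals.

\begin{lem}\label{smooth}
Every tower group embeds into $\Diff_c(I)$, $I=(0,1)$, with its generators arbitrarily $C^\infty$-close to the identity.
\end{lem}
\begin{proof}
We construct right actions $\rho_j$ of $F$ on $I$ with the same kernel as the action on $\Z^j$. They come with disjoint intervals $I_x$ and diffeomorphisms $h_x\colon I\to I_x$, for $x\in\Z^j$, such that $\rho_j(s)=h_{x\cdot s}h_x^{-1}$ on $I_x$. Let $\rho_0$ be trivial.

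Given $\rho_j$, choose $\tau\ne\mathrm{id}$ in $\Diff_c(I)$. Let $\rho_{j+1}(s)$ equal $h_{x\cdot s}\tau^{c_j(x,s)}h_x^{-1}$ on $I_x$, and $\rho_j(s)$ elsewhere. This changes $\rho_j(s)$ on compact subsets of finitely many intervals. So $\rho_{j+1}$ is smooth, and it tends to $\rho_j$ as $\tau\to\mathrm{id}$ with fixed support. It has the required kernel. Finally, let $h$ map $I$ affinely onto an interval whose $\tau$-iterates are disjoint, and put $h_{(x,n)}=h_x\tau^nh$.
\end{proof}

\begin{lem}[Cutting off with margins]\label{margin}
Let $P=F/N$ be poly-$\Z$ and let $\ell\ge1$. There is a tower action with finitely supported $c_j$ such that, for words of length at most $\ell$:
\begin{enumerate}
\item $0\cdot u=0$ if and only if $u\in N$;
\item any two words $u,v\in N$ act by commuting permutations.
\end{enumerate}
\end{lem}
\begin{proof}
Let $P=P_0\triangleright\dots\triangleright P_k=1$ have infinite cyclic factors. Each map $P_{j+1}\backslash P\to P_j\backslash P$ is a principal $\Z$-bundle. So the right action on $P$ is a tower action on $\Z^k$, with the identity at $0$. Denote it by $*$, and its functions by $\bar c_j$. Put
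\[
D_j(r)=\{0*u:|u|\le r\}\subset\Z^j,\qquad r_j=2\ell(k-j).
\]
Let $c_j(x,s)=\bar c_j(x,s)$ for $x\in D_j(r_j)$, and $c_j(x,s)=0$ otherwise.

Write $x_j\in\Z^j$ for the projection of $x\in\Z^k$. If $x_j\in D_j(r_j-\ell)$, then the two actions of any word of length at most $\ell$ agree on $x_{j+1}$, since no modified value is met at a level $i\le j$. Taking $x=0$ proves (1).

For (2), fix $x$, and let $j\le k-1$ be maximal with $x_j\in D_j(r_j-\ell)$. Then $u$ and $v$ fix $x_{j+1}$. If $j+1=k$, they commute at $x$. Otherwise $x_{j+1}\notin D_{j+1}(r_{j+1}-\ell)$. So the paths traced by $u$ and $v$ from $x_{j+1}$ avoid $D_{j+1}(r_{j+1}-2\ell)=D_{j+1}(r_{j+2})$. All $c_i$ with $i\ge j+2$ vanish above these paths. Thus $u$ and $v$ act on the fiber over $x_{j+1}$ by adding constants to one and the same coordinate, and they commute there.
\end{proof}

\begin{prop}\label{lamp}
If a crowded group $\Lambda$ is a limit of poly-$\Z$ groups, then some crowded group is a limit of tower groups.
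\end{prop}
\begin{proof}
Write $\Lambda=F/N$. For each $\ell$, apply Lemma~\ref{margin} to a poly-$\Z$ group with the same relations of length at most $\ell$ as $\Lambda$. Add one more coordinate, and one more generator $b$, which increases this coordinate by $1$ above $0\in\Z^k$ and does nothing else. Let $\Delta$ be a limit of these tower groups.

The following statements hold in $\Delta$, since each instance holds for large $\ell$. The image of $N$ is abelian. The conjugate $ubu^{-1}$, for $u\in F$, depends only on the image $\lambda\in\Lambda$ of $u$; call it $b_\lambda$. The $b_\lambda$ are distinct, and they generate an abelian group $M$. So $M$ and the image of $N$ generate an abelian group $A$.

Let $\xi$ be $\varepsilon$-slow on $\Delta$. Average the kernel $\langle\xi(ag),\xi(ah)\rangle$ over $a\in A$ with an invariant mean. This gives an $\varepsilon$-slow map $\bar\xi$ that is equivariant for an orthogonal representation of $A$. For $u\in F$, consider the spectral measure of $\bar\xi(u)$ on the dual group $\widehat M$. Since $N$ commutes with $M$, it depends only on $\lambda$; call it $\mu_\lambda$. Choose a measure $\mu$ dominating all $\mu_\lambda$, and put $\zeta(\lambda)=(d\mu_\lambda/d\mu)^{1/2}$. As $\|\mu_\lambda-\mu_{\lambda s}\|\le2\varepsilon$, the map $\zeta$ is $\sqrt{2\varepsilon}$-slow on $\Lambda$.

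If $u'$ represents $\lambda'$, then $b_{\lambda'}u'=u'b$ is adjacent to $u'$. Regarding $b_{\lambda'}$ as a function on $\widehat M$, we obtain
\[
\|\bar\xi(u)-\bar\xi(b_{\lambda'}u)\|=\|(1-b_{\lambda'})\zeta(\lambda)\|\le\varepsilon+2\|\zeta(\lambda)-\zeta(\lambda')\|.
\]
Now let $\varepsilon$ be small in terms of $\delta$. Since $\Lambda$ is crowded, there are $u$ and arbitrarily many distinct $\lambda_i$ for which the average of $\|\bar\xi(u)-\bar\xi(b_{\lambda_i}u)\|^2$ is less than $\delta$. Then \eqref{crowd} holds for $g=au$ and $h_i=ab_{\lambda_i}u$, with a suitable $a\in A$.
\end{proof}

\subsection{Accessible subgroups and balls}
In higher dimensions, periodic orbits are available. The next argument uses small rational rotations, in the manner of Anosov and Katok \cite{AK}.

\begin{lem}\label{disc}
Let $G$ be finitely generated, $K\le G$ accessible, and $\psi\colon K\to\Z$ a homomorphism. For $d\ge2$, there are compactly supported volume-preserving smooth actions of $G$ on the open $d$-ball, arbitrarily close to the trivial action, with kernel contained in $\ker\psi$.
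\end{lem}
\begin{proof}
Let $(K_i,\psi_i,n_i)$ be a chain for $K$. We construct actions $\rho_i$, round balls $D_i$ and finite index subgroups $L_i\le K_i$ such that $L_i$ fixes $D_i$ pointwise and the sets $\rho_i(g)D_i$, $g\in G/L_i$, are disjoint. Start with the trivial action.

Let $T_\theta$ be the flow on $D_i$ that rotates the first two coordinates about the center by the angle $\theta\eta(x)$, where $\eta$ is a radial cutoff function equal to $1$ near the center. It preserves volume. Choose representatives $t_a$ for $G/L_i$. If $gt_a=t_bl$ with $l\in L_i$, put
\[
\rho_{i+1}(g)=\rho_i(t_b)\,T_{2\pi\psi_i(l)/n}\,\rho_i(t_a)^{-1}\quad\text{on }\rho_i(t_a)D_i,
\]
and put $\rho_{i+1}(g)=\rho_i(g)$ elsewhere. Here $n$ is a multiple of $n_i$. This is a smooth action, and it tends to $\rho_i$ as $n\to\infty$. Let $L_{i+1}=L_i\cap\psi_i^{-1}(n\Z)$, and let $D_{i+1}$ be a small ball, off the axis, on which $\eta=1$. At the end of the chain, make one more such modification using $\psi$.
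\end{proof}

\section{Wall systems and graphs of large girth}\label{s:walls}

From now on $F$ is free on a set $S$ with $400$ elements.

\begin{defn}
A \emph{wall system} consists of a finite group $Q$, a finite $Q$-set $W$ with an invariant reflexive symmetric relation $\sim$, and elements $w_s\in W$ and $q_s\in Q$ for $s\in S$. Let $A$ be the right-angled Artin group on $W$ in which related generators commute. Define $\varphi\colon F\to A\rtimes Q$ by $\varphi(s)=w_sq_s$.

Let $Y$ be the graph with vertex set $Q$ and an edge labelled $s$ from $q$ to $qq_s$. The \emph{wall} of this edge is $qw_s$. The walls $w_1,w_2,\dots$ of a word are those of the path that reads it from $1$. Reading it from another vertex translates them.

Let $\mathcal L$ be a set of reduced words closed under taking subwords. The system is \emph{$(r,g)$-separating} on $\mathcal L$ if, for all words in $\mathcal L$,
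\[
w_i\ne w_j\ \text{ when }0<j-i\le g,\qquad w_i\not\sim w_j\ \text{ when }r\le j-i\le g.
\]
\end{defn}

The $A$-component of $\varphi(u)$ is $w_1^{\pm1}w_2^{\pm1}\cdots$, with the exponents of $u$. For $X\subset W$, let $A(X)$ be the subgroup generated by $X$. Put $\st w=\{v:v\sim w\}$.

We shall use the right-angled Coxeter group with generators $\sigma_w$, which is a quotient of $A$. Its Tits representation on $\Z^W$ is $\sigma_wy=y-2\beta(e_w,y)e_w$, where $\beta(e_w,e_v)$ is $1$ if $v=w$, $0$ if $v\ne w$ and $v\sim w$, and $-1$ otherwise. We recall three standard facts \cite{Davis}.
\begin{itemize}
\item The representation is faithful. An element whose rows indexed by $W\setminus X$ are those of the identity lies in $\langle\sigma_w:w\in X\rangle$.
\item A word in the $\sigma_w$ is reduced unless two equal letters are separated only by letters commuting with them.
\item A reduced word for an element of $\langle\sigma_w:w\in X\rangle$ uses only letters from $X$.
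\end{itemize}

\begin{lem}\label{cong}
The kernel $A_j$ of the Tits representation of $A$ modulo $2^j$ is accessible in $A$.
\end{lem}
\begin{proof}
We have $A_1=A$. For $a=w_1^{\epsilon_1}\cdots w_m^{\epsilon_m}$, write $\sigma_i=\sigma_{w_i}$. Let $h_i=\sigma_{i+1}\cdots\sigma_m$ if $\epsilon_i=1$, and $h_i=\sigma_i\cdots\sigma_m$ if $\epsilon_i=-1$. Put
\[
\psi_{w,v}(a)=\sum_{i:\,w_i=w}\epsilon_i\,[\beta(e_w,h_ie_v)],
\]
where brackets denote the residue in $\{0,\dots,2^j-1\}$. This integer is unchanged by free cancellation and by the relations of $A$. It is additive on $A_j$. The $(w,v)$-entry of $\sigma_1\cdots\sigma_m-1$ is congruent to $-2\psi_{w,v}(a)$ modulo $2^{j+1}$. So $A_{j+1}$ is the subgroup of $A_j$ on which all $\psi_{w,v}$ are divisible by $2^j$.
\end{proof}

\begin{lem}[Refinement]\label{refine}
Let a wall system be $(r,3r)$-separating on $\mathcal L$. Let $O\subset W$ be such that no word of length $r$ in $\mathcal L$ has all its walls in one translate of $O$. Then for each $g$ there is a wall system, denoted by primes, such that:
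\begin{enumerate}
\item it is $(3r,g)$-separating on $\mathcal L$, and $|Q'|\le e^{Cg}$ with $C$ independent of $g$;
\item there are a surjection $Q'\to Q$ and an equivariant map $W'\to W$ taking $q'_s$ to $q_s$ and $w'_s$ to $w_s$, and $\ker(F\to Q')=\varphi^{-1}(A_\ell)$ for some $\ell$;
\item $\varphi'=\iota\circ\varphi$ for a homomorphism $\iota$ such that $\iota(A(O))$ is virtually abelian.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\ell=4g+3$, and denote reduction modulo $A_\ell$ by a bar. Put $Q'=\bar A\rtimes Q$, so that $|Q'|\le|Q|2^{\ell|W|^2}$. Let
\[
W'=\bigsqcup_{w\in W}\bar A/\bar A(\st w),
\]
with its natural $Q'$-action, and let $\hat w$ be the trivial coset at $w$. Let $\sim'$ consist of the $Q'$-translates of the pairs $(\hat w,\hat v)$ with $w\sim v$, and of the pairs $(\bar a\hat w,\bar b\hat v)$ with $w,v\in O$ and $a,b\in A(O)$. Then $\iota(w)=(\hat w,\bar w)$ and $\iota(q)=(1,q)$ define a homomorphism $A\rtimes Q\to A'\rtimes Q'$. Put $w'_s=\hat w_s$ and $q'_s=\bar w_sq_s$. Only separation remains to be checked.

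Take a word in $\mathcal L$ with walls $w_1,\dots,w_j$, where $0<j-1\le g$. Write $\sigma_i=\sigma_{w_i}$, $h=\sigma_2\cdots\sigma_{j-1}$ and $\tau=h\sigma_jh^{-1}$. The word $\sigma_1\cdots\sigma_j$ is reduced: equal letters are more than $3r$ apart, and $\sigma_i$ does not commute with $\sigma_{i+r}$. Up to translation, the first and last new walls are $\hat w_1$ and $\bar h\hat w_j$. The entries of $\tau$ are at most $3^{2g+1}<2^{\ell-1}$ in absolute value, so they are determined by their residues.

If these two walls are equal, then $w_j=w_1$ and $\bar h\in\bar A(\st w_1)$. Thus $\bar\tau=\bar\sigma_1$, so $\tau=\sigma_1$ and $\sigma_1\cdots\sigma_j=h$. This contradicts reducedness.

Suppose they are related and $j-1\ge3r$. Then there is a set $X$, empty or a translate of $O$, such that $Z=\st w_1\cup X$ satisfies $w_j\in Z$ and $\bar h\in\bar A(Z)\bar A(\st w_j)$. Hence $\bar\tau\in\bar A(Z)$. The rows of $\tau$ outside $Z$ are therefore those of the identity, and $\tau\in\langle\sigma_w:w\in Z\rangle$. Choose $m\in[r+1,2r]$ with $w_m\notin X$. Then $w_m\notin Z$, and it suffices to show that $\sigma_m$ occurs in a reduced word for $\tau$.

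Call $i\in[2,j]$ \emph{active} if there is an increasing sequence from $i$ to $j$ whose consecutive terms carry noncommuting letters. The index $m$ is active, because $j-m$ is a sum of integers in $[r,2r)$. An inactive letter commutes with all later active ones. So $\tau=p\sigma_jp^{-1}$, where $p$ is the subword of active letters of $h$. The word $p\sigma_j$ is reduced, and each letter of $p$ is followed in $p\sigma_j$ by one that does not commute with it. Hence $p\sigma_jp^{-1}$ is reduced.
\end{proof}

\begin{prop}\label{trunk}
There are a quotient $\Gamma$ of $F$, integers $g_n\to\infty$, a sequence of finite groups $\cdots\to Q_{n+1}\to Q'_n\to Q_n\to\cdots$ with compatible homomorphisms from $F$ and Cayley graphs $Y'_n,Y_n$, and connected subgraphs $B_n\subset Y_n$ containing $1$, such that:
\begin{enumerate}
\item $\Gamma$ is residually poly-$\Z$, and $F\to Q'_n$ factors through $\Gamma$, with accessible kernel in $\Gamma$;
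\item $B_n$ has all degrees at least $3$ and girth greater than $g_n$, and $|Q_n|\le2^{g_n^2}$;
\item reduced paths in $B_n$ of length at most $g_n$ read geodesic words of $\Gamma$, and $\pi_1(B_n)$ has amenable image in $\Gamma$;
\item if $u$ is a reduced word read in $B_n$, then for $|u|\le g_n^4$ no path reading $u$ in $Y'_n$ repeats an edge, and for $|u|\ge g_n^2$ it cannot be read in any $B_m$ with $m>n$.
\end{enumerate}
Each $g_n$ can be taken arbitrarily large once the earlier stages are fixed.
\end{prop}
\begin{proof}
At stage $n$ we define a set $\mathcal F_n$ of reduced words of length $g_n^2$, closed under inversion, with $|\mathcal F_n|\le40^{g_n^2}$. A reduced word is \emph{$n$-good} if it has no subword in $\mathcal F_1\cup\dots\cup\mathcal F_n$. Let $\mathcal L_n$ be the set of reduced words that are concatenations of two $n$-good words. Stage $n$ ends with a system that is $(r,3r)$-separating on $\mathcal L_n$ for some $r$. For $n=0$, take $Q=(\Z/5)^S$, with the edges of $Y$ as walls, equality as $\sim$, and $r=1$.

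\emph{Step 1: choosing the graph.} Apply Lemma~\ref{refine} to the last system of stage $n-1$, with $O=\varnothing$ and a large even $g=g_n$. This defines $Q_n$, $W_n$ and $Y_n$. Declare each wall \emph{open} independently with probability $1/80$. Let $O$ be the set of open walls, and call a path open if all its walls are.

Consider the tree of $(n-1)$-good words of length at most $g/2$, read from a fixed vertex. Any two of its edges lie on a path of length at most $g$ that reads a word of $\mathcal L_{n-1}$. So its edges have distinct walls and are open independently. Let $N_i$ be the number of open paths of length $i$ from the root. Given the earlier levels, $N_{i+1}$ is binomial with mean at most $10N_i$. By Chernoff's bound, if $N_i\le g^220^i$, then $N_{i+1}\le g^220^{i+1}$ except with probability $e^{-3g^2}$. There are at most $e^{Cg}$ vertices. So, with probability tending to $1$ as $g\to\infty$, we have $N_{g/2}\le30^{g/2}$ at every vertex. In that case the set $\mathcal F_n$ of $(n-1)$-good words of length $g^2$ that are read by an open path has at most $|Q_n|30^{g^2}\le40^{g^2}$ elements.

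The expected number of open edges is $5|Q_n|$. A word in $\mathcal F_m$ with $m<n$ belongs to $\mathcal L_{n-1}$, so its walls are distinct. The expected number of open paths reading such words is therefore at most $|Q_n|\sum_m2^{-g_m^2}\le|Q_n|$. The difference of the two counts is at most $400|Q_n|$, so it exceeds $3|Q_n|$ with probability at least $1/400$.

Fix $O$ for which both events occur. From the open subgraph, delete one edge of each open path reading a word in $\mathcal F_1\cup\dots\cup\mathcal F_{n-1}$. Then repeatedly delete vertices of degree at most $2$. Something remains. Let $B_n$ be a component, and translate $B_n$ and $O$ so that $1\in B_n$. All reduced paths in $B_n$ read $(n-1)$-good words. This gives the girth bound in (2) and the second assertion of (4).

\emph{Step 2: making its fundamental group virtually abelian.} Refine again on $\mathcal L_{n-1}$, with the empty set and the parameter $g^4$. This defines $Q'_n$ and gives the first assertion of (4). The new system is $(2g^2,6g^2)$-separating on $\mathcal L_n$. No word of length $2g^2$ in $\mathcal L_n$ is read by an open path. So we can refine a third time, on $\mathcal L_n$, using the preimage of $O$ and the parameter $18g^2$. This ends stage $n$. The resulting homomorphism $\varphi_n$ has virtually abelian image on $\pi_1(B_n)$, and the homomorphisms $\varphi$ of all later systems factor through it.

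\emph{Step 3: the group.} By Lemmas~\ref{cong} and~\ref{refine}(2), the kernels of the maps from $F$ to the successive finite groups lie on one infinite chain $(K_i,\psi_i,n_i)$, as in the definition of accessibility. Each $\psi_i$ used after stage $n$ vanishes on $\ker\varphi_n$. At $\ker(F\to Q_n)$, we insert into the chain the exponent sums of the walls in $W_n$, with $n_i=1$.

Let $L_i$ be the intersection of all conjugates of $\ker\psi_0,\dots,\ker\psi_{i-1}$ in $F$, and put $\Gamma=F/\bigcap_iL_i$. The conjugates of $\psi_i$ embed $L_i/L_{i+1}$ into $\Z^{[F:K_i]}$. So $F/L_i$ is poly-$\Z$, and (1) follows.

The map $F\to\Z[W_n]\rtimes Q_n$ factors through $\Gamma$. A generator changes the $\ell^1$-norm of the first component by at most one, so a word with distinct walls is geodesic in $\Gamma$. Finally, for large $i$, the image of $\pi_1(B_n)$ in $\Gamma$ is a quotient of its image in $F/L_i\times\varphi_n(F)$, which is amenable. This proves (3).
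\end{proof}

\section{Lamps over a graph and a central extension}\label{s:lamps}

Fix $B=B_n$. Its universal cover is the tree $T\subset F$ of reduced words that can be read in $B$ from $1$. Write $x(\gamma)\in B$ for the projection of $\gamma\in T$, and $\pi=\pi_1(B)$. The \emph{walk} on $T$, or on $B$, moves along each available edge with probability $1/1600$ and otherwise stays put. Its operator $\mathsf P$ is symmetric and positive. All degrees lie between $3$ and $800$, so $\|\mathsf P\|\le\rho$ on $\ell^2(T)$ for an absolute constant $\rho<1$.

\begin{constr}
A \emph{lamp system} is a group $H$ with a homomorphism $\pi\to H$ and finitely many families $(l_\gamma)_{\gamma\in T}$ in $H$, called lamps, with $l_{\eta\gamma}=\eta l_\gamma\eta^{-1}$ for $\eta\in\pi$. We assume that the lamps and $\pi$ generate $H$. The graph $\Sigma(H)$ has vertex set $H\times T$ modulo $(h\eta,\gamma)\sim(h,\eta\gamma)$. Its edges join $(h,\gamma)$ to $(h,\gamma')$ for $\gamma'$ adjacent to $\gamma$, and to $(hl_\gamma,\gamma)$ for each family. The group $H$ acts freely on the left by graph automorphisms, with one orbit for each vertex of $B$. For $\phi\in\ell^2(\Sigma(H))$, let $\En(\phi)$ be the sum of $|\phi(\sigma)-\phi(\sigma')|^2$ over all edges $\sigma\sigma'$.

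Suppose $G$ is generated by an image of $F$ and finitely many elements $l$. The lamps $l_\gamma=\gamma l\gamma^{-1}$ then define a lamp system $H(G)\le G$. The map $\Sigma(H(G))\to G$, $(h,\gamma)\mapsto h\gamma$, is $1$-Lipschitz.
\end{constr}

Let $\mathsf r$ be the right regular representation of $H$, and put $p(h)=(2+\mathsf r(h)+\mathsf r(h)^{-1})/4$. Let $\Pi_\gamma$ be the product of the $p(l_\gamma)$ over all families, in a fixed order. Let $\mathcal V\subset\ell^2(H)$ be a closed $\mathsf r$-invariant subspace. For a trajectory $\gamma_0,\dots,\gamma_t$ of the walk, let $\nu$ be the norm on $\mathcal V$ of
\[
\Pi_{\gamma_0}^*\,(\Pi_{\gamma_1}\Pi_{\gamma_1}^*)\cdots(\Pi_{\gamma_{t-1}}\Pi_{\gamma_{t-1}}^*)\,\Pi_{\gamma_t}.
\]

\begin{lem}\label{gap}
Suppose that, for some $t\ge1$, we have $\mathbb E\nu^2\le e^{-\delta t}$ for every $\gamma_0$. Then $\|\phi\|^2\le C\En(\phi)$ whenever all $\phi(\cdot,\gamma)$ lie in $\mathcal V$. The constant $C$ depends only on $\delta$ and on the number of families.
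\end{lem}
\begin{proof}
The operator $\mathsf R=\Pi^*\mathsf P\Pi$ on these functions is positive. The uniform measure on $B$ is stationary, so the Cauchy--Schwarz inequality gives $\|\mathsf R^t\|^2\le e^{-\delta t}$. Hence $\|\mathsf R\|\le e^{-\delta/2}$. On the other hand, $\mathsf R$ is a product of a bounded number of contractions, each of which moves $\phi$ by at most a constant times $\En(\phi)^{1/2}$.
\end{proof}

\begin{rmk}\label{expand}
We estimate $\nu$ as follows. The walk visits all vertices of the geodesic $[\gamma_0,\gamma_t]$, and its first visits occur in order. Select some lamps along this geodesic, and keep one factor $p(l_\gamma)$ for each of them, at the first visit. Expand every other factor as a convex combination of group elements, and move these to the right. So $\nu$ is at most the largest norm of an ordered product $\prod p(\tilde l_\gamma)$ over the selected lamps. Here $\tilde l_\gamma$ is a conjugate of $l_\gamma$ in the subgroup generated by all lamps.
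\end{rmk}

\begin{lem}\label{mean}
Let $H$ be amenable, and let $d$ be the maximal degree of $\Sigma(H)$. There is a mean $\mathfrak m$ on $\Sigma(H)$ with the following property. Suppose $h\in H$ satisfies $\|\phi-\phi\circ h\|^2\le\alpha\|\phi\|^2+C\En(\phi)$ for all $\phi\in\ell^2(\Sigma(H))$. Then every bounded Hilbert space valued function $\xi$ that varies by at most $\varepsilon$ along edges satisfies
\[
\mathfrak m\,\|\xi-\xi\circ h\|^2\le\alpha\sup\|\xi\|^2+Cd\varepsilon^2 .
\]
\end{lem}
\begin{proof}
Choose orbit representatives, and identify the vertex set with $H\times B$. Let $\Phi_i$ be a two-sided F{\o}lner sequence of $H$, and let $\mathfrak m$ be an ultralimit of the averages over $\Phi_i\times B$. Apply the hypothesis to the coordinates of $1_{\Phi_i\times B}\,\xi$.
\end{proof}

\begin{constr}
Let $\mathcal N$ be the central extension of $\Z[\Gamma]\oplus\Z[\Gamma]$ with generators $a_x,a'_x$ for $x\in\Gamma$, and independent central generators $c_R$ for $R\in\{2,4,8,\dots\}$, subject to
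\[
[a_x,a_y]=[a'_x,a'_y]=1,\qquad
[a_x,a'_y]=\begin{cases}c_R&\text{if }d_\Gamma(x,y)=R\in\{2,4,8,\dots\},\\1&\text{otherwise.}\end{cases}
\]
Put $\Lambda=\mathcal N\rtimes\Gamma$. It is generated by $S$, $a_1$ and $a'_1$.
\end{constr}

\begin{prop}\label{heis}
The group $\Lambda$ is crowded and is a limit of poly-$\Z$ groups.
\end{prop}
\begin{proof}
Given $m$, choose quotients $\Gamma\to P\to\bar P$ that are injective on the $4m$-ball, with $P$ poly-$\Z$ and $\bar P$ finite. Define $\bar{\mathcal N}$ like $\mathcal N$, using $\bar P$ with its word metric, and only the $c_R$ with $R\le2m$. This group is finitely generated, torsion-free and nilpotent. So $\bar{\mathcal N}\rtimes P$ is poly-$\Z$, and its marked generators satisfy the same relations of length at most $m$ as those of $\Lambda$.

Now fix $\delta>0$, a power of two $R$, and $n$ with $g_n\ge2R$. The group $H=H(\Lambda)$ is amenable and contains $c_R$. Let $\mathcal V\subset\ell^2(H)$ be the spectral subspace on which $|1-c_R|\ge\delta$. There is $q=q(\delta)<1$ such that $\|p(a)p(a')\|\le q$ on $\mathcal V$ whenever $[a,a']=c_R$. Indeed, a unit vector whose norm is almost preserved by $p(a)p(a')$ is almost fixed by $a'$ and by $a$, hence by $c_R$.

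Take $t=LR$, where the absolute constant $L$ satisfies $801^2\rho^L\le e^{-1}$. Except with probability $e^{-R}$, the geodesic $[\gamma_0,\gamma_t]$ has length at least $2R$. Let $y_0,y_1,\dots$ be its vertices. Select the lamps $a_{y_i}$ and $a'_{y_{i+R}}$ for $0\le i<R/2$. By Proposition~\ref{trunk}(3),
\[
d_\Gamma(y_i,y_{j+R})=R+j-i\in(R/2,3R/2),
\]
and this is a power of two only if $i=j$. So the selected lamps form $R/2$ mutually commuting pairs, each with commutator $c_R$. The same holds for their conjugates in $\mathcal N$. Remark~\ref{expand} gives $\mathbb E\nu^2\le e^{-R}+q^R$. By Lemma~\ref{gap}, for all $R\ge R_0(\delta)$ and all $\phi\in\ell^2(\Sigma(H))$,
\[
\|\phi-\phi\circ c_R\|^2\le\delta^2\|\phi\|^2+C(\delta)\En(\phi).
\]

Let $\xi$ be $\varepsilon$-slow on $\Lambda$, and let $N$ be given. Choose $N$ distinct powers of two $R_i\ge R_0(\delta)$, and then a large $n$. Pull $\xi$ back to $\Sigma(H)$. If $\varepsilon$ is small in terms of $\delta$ alone, Lemma~\ref{mean} gives $\mathfrak m\|\xi-\xi\circ c_{R_i}\|^2<2\delta^2$ for each $i$. So there is $g\in\Lambda$ with $\frac1N\sum_i\|\xi(g)-\xi(c_{R_i}g)\|^2<2\delta^2$.
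\end{proof}

\section{A Poincar\'e inequality for the powers of one element}\label{s:fixed}

In this section $\lesssim$ denotes inequality up to an absolute constant. At stage $n$, write $g=g_n$, $k=g^3$ and $J=2^{7k}$. We take $g$ large, both absolutely and in terms of the earlier stages.

\subsection{Random labels}
Call a geodesic in $T$ \emph{rich} if it projects onto at least $3k$ vertices of $B$.

\begin{lem}\label{rich}
There are absolute constants $L\in\mathbb N$ and $\delta>0$ such that, for $t=Lk$, the geodesic $[\gamma_0,\gamma_t]$ is rich with probability at least $1-e^{-\delta t}$.
\end{lem}
\begin{proof}
At most $800^{6k}$ connected sets of fewer than $3k$ vertices contain $x(\gamma_0)$. In such a set, at most $3k$ reduced paths of length at most $g/2$ start at any given vertex, because the girth exceeds $g$. So at most $(t+1)(3k)^{2t/g+1}=e^{o(t)}$ reduced paths of length at most $t$ start at $x(\gamma_0)$ and stay in the set. Each endpoint has probability at most $\rho^t$.
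\end{proof}

\begin{lem}\label{labels}
There is an absolute constant $\kappa$ with the following property. One can color the edges of $B$ with $\kappa$ colors, and choose $\alpha_i(x),\alpha'_i(x)\in\FF_2^k$ and integers $j_i(x)\in(J/2,J]$ for $x\in B$ and $1\le i\le\kappa$, so that for every subtree $Z\subset B$ with $k$ vertices:
\begin{enumerate}
\item[(a)] no $q\ne1$ in $Q_n$ maps $Z$ into $B$ preserving colors;
\item[(b)] the $\alpha_i(x)$ with $x\in Z$ span $\FF_2^k$, and so do the $\alpha'_i(x)$;
\item[(c)] for each $\theta\in[-\pi,\pi]$, some $j=j_i(x)$ with $x\in Z$ satisfies $|1-e^{\mathrm ij\theta}|\ge\frac1{10}\min(1,J|\theta|)$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose everything independently and uniformly. There are at most $2^k800^{2k}$ subtrees $Z$; fix one. Since $q\ne1$ fixes no edge, $Z$ has at least $(k-1)/3$ edges $e$ for which the pairs $\{e,qe\}$ are disjoint. So (a) fails with probability at most $2^k\kappa^{-(k-1)/3}$. Condition (b) fails with probability at most $2^{k+1-\kappa k}$.

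Condition (c) is automatic for $J|\theta|\le\pi$. For other $\theta$, summing a geometric series gives $|\mathbb Ee^{\mathrm ij\theta}|\le0.95$. So $|1-e^{\mathrm ij\theta}|\ge0.2$ with probability at least $0.01$. It suffices to obtain this bound on a net of spacing $1/(10J)$. Thus (c) fails with probability at most $64J\cdot0.99^{\kappa k}$. For large $\kappa$, the sum of these probabilities over all $Z$ is less than $1$.
\end{proof}

Let $X=\FF_2^k$. Let $E$ be the group of permutations of $X\times\FF_3$ generated by the \emph{translations} $(y,m)\mapsto(y+\alpha,m)$ and the \emph{sign changes} $(y,m)\mapsto(y,(-1)^{\alpha'\cdot y}m)$. It is a Heisenberg group of order $2^{2k+1}$, with central element $c\colon(y,m)\mapsto(y,-m)$. The group $U=\FF_3^X$ acts by $(y,m)\mapsto(y,m+u(y))$. It is normalized by $E$, and $c$ acts on it by $-1$. It is an irreducible $E$-module, since the sign changes separate the coordinate lines and the translations permute them transitively. Put $V=\Z[X\times\FF_3]$.

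The following is the argument of \cite{ALW} for irreducible modules.

\begin{lem}\label{alw}
There are $\beta_1,\dots,\beta_5\in U$ such that each nonzero linear form on $U$ is nonzero on $e\beta_i$ for at least a third of the pairs $(e,i)\in E\times\{1,\dots,5\}$.
\end{lem}
\begin{proof}
Choose the $\beta_i$ uniformly, and fix a form $\chi\ne0$. By irreducibility, some forms $\chi\circ e_1,\dots,\chi\circ e_{|X|}$ are a basis of $U^*$. For each $e$, the $5|X|$ events $\chi(e_je\beta_i)\ne0$ are independent, with probability $2/3$. The proportion in the statement is the average over $e$ of their empirical frequencies. By convexity of the exponential, Hoeffding's bound applies to this average. So it is less than $1/3$ with probability at most $e^{-10|X|/9}<3^{-|X|}$.
\end{proof}

\subsection{The group}
\begin{constr}\label{G}
Let $F^\kappa$ be free on $S\times\{1,\dots,\kappa\}$. The coloring embeds each $T$ and $\pi$ into $F^\kappa$, and we use these embeddings to form lamp systems. Replace every edge of $Y'_n$ by $\kappa$ colored copies. Call a copy \emph{allowed} if it lies over an edge of $B_n$ and has the color of that edge. Let $\Omega_n$ be the set of pairs $(q,f)$, where $q\in Q'_n$ and $f$ is an $\FF_2$-valued function on the edges that are not allowed. The group $F^\kappa$ acts on $\Omega_n$ on the right: it moves $q$, and it flips the value of $f$ on each such edge that is crossed. A point $(q,f)$ is \emph{active} if $f=0$ and $q$ lies over a vertex $x$ of $B_n$.

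Consider the group
\[
\prod_n\big(V_n\rtimes(U_n\rtimes E_n)\big)^{\Omega_n}\rtimes\operatorname{Sym}(\Omega_n),
\]
whose $n$-th factor we call \emph{level $n$}. Define elements $a_i,a'_i$ $(1\le i\le\kappa)$, $b_i$ $(1\le i\le5)$ and $v_i$ $(0\le i\le\kappa)$ as functions on each $\Omega_n$. They are trivial at inactive points. At an active point over $x$:
\begin{itemize}
\item $a_i$ is the translation by $\alpha_i(x)$, and $a'_i$ is the sign change by $\alpha'_i(x)$;
\item $b_i$ is $\beta_i\in U$;
\item $v_i$ is $j_i(x)1_{X\times\{0\}}\in V$, where $j_0(x)=1$.
\end{itemize}
Thus $l_\gamma(\omega)=l(\omega\gamma)$ for each of them. Let $G_1$ be generated by $F^\kappa$ and the $a_i,a'_i$. Adding the $b_i$ gives $G_2=M'\rtimes G_1$, and adding the $v_i$ gives $G_3=M\rtimes G_2$. The groups $M'$ and $M$ are abelian.

Let $\hat F$ be free on the generators of $G_2$. Let $N$ be the kernel of the map $\hat F\to\Gamma$ that forgets colors and kills the $a_i,a'_i,b_i$. At level $n$, the kernel of $\hat F\to Q'_n$ has solvable image of derived length at most $4$. So the fourth derived subgroup $N^{(4)}$ is trivial in $G_2$. Put $\tilde G=M\rtimes(\hat F/N^{(4)})$.
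\end{constr}

Let $\Omega^*\subset\Omega_n$ be the set of active points over $1\in B_n$. It is $\pi$-invariant, and each lamp $l_\gamma$ with $\gamma\in T$ is constant on it.

\begin{lem}\label{sep}
Let $[\gamma,\gamma']\subset T$ have length at most $t$ and project onto at least $k$ vertices of $B_n$. If $m\ge n$ and $\omega\in\Omega_m$, and if $\omega\gamma$ and $\omega\gamma'$ are both active, then $m=n$ and $\omega\in\Omega^*$.
\end{lem}
\begin{proof}
By Proposition~\ref{trunk}(4), the path in $Y'_m$ reading $\gamma^{-1}\gamma'$ repeats no edge. Since $f=0$ at both ends, all its edges are allowed. So this word is read in $B_m$, with the correct colors. The same proposition forces $m=n$. By Lemma~\ref{labels}(a), $\omega$ lies over $1\in Q_n$. Reading $\gamma$ from $\omega$ then uses only allowed edges, so $\omega$ is active.
\end{proof}

\subsection{The inequality}
\begin{prop}\label{poincare}
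Let $G$ be a quotient of $\tilde G$ through which $\tilde G\to G_3$ factors. For each $n$, the lamp system $H=H(G)$ over $B_n$ is amenable. It contains a nonzero element $z\in M$, supported at level $n$, such that:
\begin{enumerate}
\item $\|\phi-\phi\circ z^j\|^2\lesssim\En(\phi)$ for all $0\le j\le J$ and $\phi\in\ell^2(\Sigma(H))$;
\item for some $j^*\in(J/2,J]$, the element $z^{j^*}$ moves each vertex of $\Sigma(H)$ by at most $2^{6k}$.
\end{enumerate}
\end{prop}
\begin{proof}
The kernel of $\tilde G\to\Gamma$ is solvable, so amenability follows from Proposition~\ref{trunk}(3). Write $H_i=H(G_i)$. Evaluation on $\Omega^*$ gives a homomorphism $e\colon H_1\to E$, which is onto by Lemma~\ref{labels}(b). It makes $E$ a lamp system. We identify $c$, and the elements of $U$ and $V$, with the functions that take these values on $\Omega^*$ and are trivial elsewhere.

We use three elementary observations.
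\begin{enumerate}
\item[(i)] Under a quotient of lamp systems, replacing $\phi$ by its $\ell^2$-norms on the fibers preserves the norm and does not increase $\En$.
\item[(ii)] Suppose a lamp system is $A\rtimes H'$, with $A$ abelian, and is obtained from $H'$ by adding lamps $l_i$ in $A$. For $\tau=(h,\gamma)\in\Sigma(H')$, put $l_{i,\tau}=hl_{i,\gamma}h^{-1}$. The Fourier transform in $A$ decomposes $\En$ into the forms
\[
\En_\chi(\phi)=\En(\phi)+\sum_\tau\mathsf V_\chi(\tau)|\phi(\tau)|^2,\qquad\mathsf V_\chi(\tau)=\sum_i|1-\chi(l_{i,\tau})|^2,
\]
on $\ell^2(\Sigma(H'))$, for $\chi\in\widehat A$. Translation by $a\in A$ becomes multiplication by $\chi(a)$.
\item[(iii)] If $0\le\mathsf V\lesssim1$, then $\sum(\mathsf V\circ h)|\phi|^2\lesssim\sum\mathsf V|\phi|^2+\|\phi-\phi\circ h\|^2$.
\end{enumerate}

\emph{Step 1: the element $c$.} A rich geodesic of length at most $t$ splits into three disjoint consecutive segments, each projecting onto at least $k$ vertices. Select all $a$-lamps on the first segment and all $a'$-lamps on the third. Any conjugates of them, as in Remark~\ref{expand}, generate elementary abelian $2$-groups $\mathcal A$ and $\mathcal A'$. The product in that remark is $p_{\mathcal A}p_{\mathcal A'}$, the product of their averaging projections. By Lemma~\ref{labels}(b), their images in $E/\langle c\rangle$ are all translations and all sign changes.

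Let $\mathcal A_0\le\mathcal A$ consist of the elements that are trivial at all levels below $n$. As $g$ is large, its index is at most $2^{k/2}$. Lemma~\ref{sep} gives
\[
[a,a']=c^{\,\alpha\cdot\alpha'}\qquad(a\in\mathcal A_0,\ a'\in\mathcal A'),
\]
where $\alpha,\alpha'\in\FF_2^k$ are the images of $a,a'$. Rich geodesics start at every vertex. So $c\in H_1$, and writing it as such a commutator shows that it moves each vertex of $\Sigma(H_1)$ by $O(k)$. It is central in $H_1$.

On the subspace where $c=-1$, we have $p_{\mathcal A'}\mathsf r(a)p_{\mathcal A'}=0$ for all $a\in\mathcal A_0$ with $\alpha\ne0$. Therefore
\[
\|p_{\mathcal A}p_{\mathcal A'}\|^2\le\|p_{\mathcal A'}p_{\mathcal A_0}p_{\mathcal A'}\|\le2^{-k/2}.
\]
For the lamp system $E$, the same bound holds on the whole orthogonal complement of the constants, because $\mathcal A$ and $\mathcal A'$ generate the abelian group $E/\langle c\rangle$. Lemmas~\ref{gap} and~\ref{rich} now give
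\begin{equation}\label{one}
\|\phi-\phi\circ c\|^2\lesssim\En(\phi)\ \text{ on }\Sigma(H_1),\qquad\|\phi-\phi^E\|^2\lesssim\En(\phi)\ \text{ on }\Sigma(E),
\end{equation}
where $\phi^E$ is the average over $E$.

\emph{Step 2: the group $U$.} For $\tau=(h,\gamma)\in\Sigma(H_1)$, we have $b_{i,\tau}-b_{i,c\tau}=2e(h)\beta_i\in U$. These elements span $U$, so $U\le H_2$. Apply (ii) to $H_2$, with a character $\chi$ that is nontrivial on $U$. The function
\[
\mathsf V'(\tau)=\sum_i|1-\chi(2e(h)\beta_i)|^2
\]
is at most $2\mathsf V_\chi(\tau)+2\mathsf V_\chi(c\tau)$. By (iii) and \eqref{one}, $\sum\mathsf V'|\phi|^2\lesssim\En_\chi(\phi)$. Moreover, $\mathsf V'$ is a bounded function on $\Sigma(E)$, and its average over $E$ is at least $5$ by Lemma~\ref{alw}. So (i) and the second inequality in \eqref{one} give $\|\phi\|^2\lesssim\En_\chi(\phi)$. Integrating over $\chi$, we obtain
\begin{equation}\label{two}
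\|\phi-\phi\circ u\|^2\lesssim\En(\phi)\quad\text{on }\Sigma(H_2),\text{ for all }u\in U.
\end{equation}

From any vertex, we reach a prescribed value of $e(h)$ in at most $|E||B|\le2^{3k+1}$ steps. We can apply a lamp there and retrace our steps. Hence each $2e\beta_i$ moves every vertex of $\Sigma(H_2)$ by at most $2^{3k+4}$. Each $u\in U$ is a signed sum of at most $2^k$ of these elements, so it moves every vertex by at most $2^{5k}$.

\emph{Step 3: the element $z$.} Let $z=\delta_{(0,0)}-\delta_{(0,1)}\in V$ and $u=\delta_0\in U$. Write $G=M\rtimes G'$, with $G'$ the image of $\hat F$, and apply (ii) to $H$ and the lamps $v_i$. The element $v_{i,\tau}$ depends only on the image of $\tau$ in $\Sigma(H_2)$. So, by (i), we may work on $\Sigma(H_2)$.

If $\tau$ lies over $x\in B$, the value of $v_{i,\tau}$ on $\Omega^*$ is $j_i(x)$ times the indicator of the graph of a function $X\to\FF_3$. The element $u$ shifts the value of this function at $0$, and acts trivially off $\Omega^*$. So two of the three elements $v_{i,\tau},v_{i,u\tau},v_{i,u^2\tau}$ differ by exactly $j_i(x)z$. For $i=0$, this shows $z\in H$. For $j^*=j_1(1)$, it gives the displacement bound $4(|B|+2^{5k})+2\le2^{6k}$, which is (2).

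Let $\chi(z)=e^{\mathrm i\theta}$ with $|\theta|\le\pi$. Put $\mu=\min(1,J|\theta|)$ and $\mathsf V''(x)=\sum_i|1-e^{\mathrm ij_i(x)\theta}|^2$. By (iii) and \eqref{two}, $\sum\mathsf V''|\phi|^2\lesssim\En_\chi(\phi)$. Let $\psi$ be the function on $B$ given by the $\ell^2$-norms of $\phi$ on the fibers, and let $Z=\{\mathsf V''<\mu^2/100\}$. By Lemma~\ref{labels}(c), the components of $Z$ have fewer than $k$ vertices. By Lemma~\ref{rich}, the walk stays in $Z$ for $t$ steps with probability at most $e^{-\delta t}$. So $\|1_Z\mathsf P1_Z\|\le e^{-\delta}$, and
\[
\|1_Z\psi\|^2\lesssim\En(1_Z\psi)\lesssim\En(\psi)+\|1_{B\setminus Z}\psi\|^2 .
\]
Therefore $\mu^2\|\phi\|^2\lesssim\En_\chi(\phi)$. Since $|1-\chi(z^j)|\le2\mu$ for $0\le j\le J$, integrating over $\chi$ proves (1).
\end{proof}

\section{Proofs of the main theorems}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{C}]
Write $\Lambda=F/N$, with $F$ free of finite rank. For each $\ell$, apply Lemma~\ref{margin} to a poly-$\Z$ group with the same relations of length at most $\ell$ as $\Lambda$. Let $G$ be the diagonal product of the resulting tower groups. It embeds into $\Diff_c((0,1))$ by Lemmas~\ref{smooth} and~\ref{glue}. By Lemma~\ref{margin}(1), it maps onto $\Lambda$. A finite subset of $N$ generates an abelian group in all but finitely many factors, and a solvable group in the others. So the kernel is locally solvable.
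\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Propositions~\ref{heis} and~\ref{lamp}, some sequence of tower groups converges to a crowded group. Tower groups are amenable. By Proposition~\ref{diag}, the diagonal product of a subsequence does not coarsely embed into Hilbert space. It is a subgroup of $\Diff_c((0,1))$ by Lemmas~\ref{smooth} and~\ref{glue}. The last assertion holds because exact groups and groups with the Haagerup property coarsely embed into Hilbert space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
\emph{Step 1: the action.} We use Construction~\ref{G}. Fix $n$, and let $m$ be the order of the image of $\hat F$ at level $n$. Put $K_0=\ker(\hat F\to Q'_n)$ and $K_{i+1}=[K_i,K_i]K_i^m$. Each $K_i$ is free of finite rank and contains $N^{(i)}$. So its abelianization is free abelian, and $N^{(i+1)}$ is trivial there. Together with Proposition~\ref{trunk}(1), this shows that $K=M\rtimes(K_4/N^{(4)})$ is accessible in $\tilde G$.

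The group $K_4$ is trivial at level $n$. Hence the coordinates of $V_n^{\Omega_n}$ give finitely many homomorphisms $K\to\Z$, and their common kernel is trivial at level $n$. Apply Lemma~\ref{disc} to all of them, for all $n$, and then Lemma~\ref{glue}. We obtain a volume-preserving action of $\tilde G$ on the ball whose kernel is trivial in $G_3$. Its image $G$ satisfies Proposition~\ref{poincare}.

\emph{Step 2: non-embeddability.} Suppose $f$ is a $1$-Lipschitz coarse embedding of $G$ into a Banach space whose unit sphere has a uniform embedding $\Theta$ into Hilbert space. Fix $n$, pull $f$ back to $\Sigma(H)$, and put
\[
D(\sigma)=f(z\sigma)-f(\sigma).
\]
This function varies by at most $2$ along edges. It is bounded, because $z$ has finitely many conjugates. These conjugates are nonzero elements of $M$ supported at level $n$, so their least word length tends to infinity with $n$. Hence $R_n=\inf_\sigma\|D(\sigma)\|\to\infty$.

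The unit vector field $w=D/\|D\|$ varies by at most $4/R_n$ along edges. Apply Proposition~\ref{poincare}(1) and Lemma~\ref{mean} to $\Theta\circ w$ and to $\|D\|$. Uniformly for $0\le j\le J$, we obtain
\[
\mathfrak m\,\|w\circ z^j-w\|\to0\quad(n\to\infty),\qquad\mathfrak m\,\big|\|D\circ z^j\|-\|D\|\big|\lesssim1 .
\]
So, for large $n$, the mean of $\|D\circ z^j-D\|/\|D\|$ is at most $1/2$ for all these $j$. Averaging over $0\le j<j^*$, we find a vertex $\sigma$ with
\[
\|f(z^{j^*}\sigma)-f(\sigma)\|=\Big\|\sum_{0\le j<j^*}D(z^j\sigma)\Big\|\ge\frac{j^*}4\|D(\sigma)\|\ge2^{7k-3}R_n .
\]
By Proposition~\ref{poincare}(2), the left-hand side is at most $2^{6k}$. This is a contradiction for large $n$.
\end{proof}

\begin{thebibliography}{GWXY23}
\bibitem[Ago08]{Agol} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).
\bibitem[AGS12]{AGS} G.~Arzhantseva, E.~Guentner and J.~\v{S}pakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. 22 (2012).
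\bibitem[AK70]{AK} D.~Anosov and A.~Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).
\bibitem[ALW01]{ALW} N.~Alon, A.~Lubotzky and A.~Wigderson, \emph{Semi-direct product in groups and zig-zag product in graphs: connections and applications}, FOCS 2001.
\bibitem[AO14]{AO} G.~Arzhantseva and D.~Osajda, \emph{Graphical small cancellation groups with the Haagerup property}, preprint, 2014.
\bibitem[AT15]{AT1} G.~Arzhantseva and R.~Tessera, \emph{Relative expanders}, arXiv:1402.1481.
\bibitem[AT19]{AT2} G.~Arzhantseva and R.~Tessera, \emph{Admitting a coarse embedding is not preserved under group extensions}, arXiv:1605.01192.
\bibitem[BFGM07]{BFGM} U.~Bader, A.~Furman, T.~Gelander and N.~Monod, \emph{Property (T) and rigidity for actions on Banach spaces}, Acta Math. 198 (2007).
\bibitem[BKK19]{BKK} H.~Baik, S.-h.~Kim and T.~Koberda, \emph{Unsmoothable group actions on compact one-manifolds}, J. Eur. Math. Soc. 21 (2019).
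\bibitem[CI11]{CI} I.~Chifan and A.~Ioana, \emph{On relative property (T) and Haagerup's property}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem[CWZ26]{CWZ} Q.~Cheng, Y.~Wang and Y.~Zhang, \emph{Uniform embeddings of Banach space spheres into Hilbert spaces and Property (H)}, arXiv:2610.06543.
\bibitem[Dav08]{Davis} M.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.
\bibitem[DT26]{DT} J.~Deng and G.~Tian, \emph{Higher-order derivatives and their applications to diffeomorphism groups}, arXiv:2610.40062.
\bibitem[GHW05]{GHW} E.~Guentner, N.~Higson and S.~Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005).
\bibitem[GWXY23]{GWXY} S.~Gong, J.~Wu, Z.~Xie and G.~Yu, \emph{The Novikov conjecture, the group of diffeomorphisms and continuous fields of Hilbert-Hadamard spaces}, arXiv:2310.01219.
\bibitem[GWY21]{GWY} S.~Gong, J.~Wu and G.~Yu, \emph{The Novikov conjecture, the group of volume preserving diffeomorphisms and Hilbert-Hadamard spaces}, Geom. Funct. Anal. 31 (2021).
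\bibitem[HW08]{HW} F.~Haglund and D.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem[KY12]{KY} G.~Kasparov and G.~Yu, \emph{The Novikov conjecture and geometry of Banach spaces}, Geom. Topol. 16 (2012).
\bibitem[Laf09]{Lafforgue} V.~Lafforgue, \emph{Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide}, J. Topol. Anal. 1 (2009).
\bibitem[Nav08]{Navas} A.~Navas, \emph{Growth of groups and diffeomorphisms of the interval}, Geom. Funct. Anal. 18 (2008).
\bibitem[OAI26]{OAI} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprint, 2026.
\bibitem[Oza04]{Ozawa} N.~Ozawa, \emph{A note on non-amenability of $B(\ell_p)$ for $p=1,2$}, Internat. J. Math. 15 (2004).
\bibitem[Ric15]{Ricard} \'E.~Ricard, \emph{H\"older estimates for the noncommutative Mazur maps}, Arch. Math. 104 (2015).
\bibitem[STY02]{STY} G.~Skandalis, J.-L.~Tu and G.~Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology 41 (2002).
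\bibitem[Osa18]{Osajda} D.~Osajda, \emph{Residually finite non-exact groups}, arXiv:1703.03791.
\bibitem[Thu74]{Thurston} W.~Thurston, \emph{A generalization of the Reeb stability theorem}, Topology 13 (1974).
\bibitem[Yu00]{Yu00} G.~Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000).
\bibitem[Yu19]{YuSurvey} G.~Yu, \emph{The Novikov conjecture}, arXiv:1905.12427.
\end{thebibliography}

\end{document}
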